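\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,hyperref}
\usepackage[T1]{fontenc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\wh}{\widehat}
\newcommand{\sr}{\mathrm{sr}}
\newcommand{\sco}{\mathrm{sc}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\EP}{\mathrm{EP}}
\newcommand{\Iw}{\mathrm{Iw}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Ad}{Ad}
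\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Endoscopic transfer over local function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Langlands--Shelstad transfer conjecture for every connected reductive group $G$ over a local field of characteristic $p>0$: each test function on $G$ has a matching function on each endoscopic group. There is no restriction on $p$ or on the ramification of the groups. It follows that matching functions exist for the adelic transfer factor of a global function field. The proof does not pass to the Lie algebra. We show that, up to commutators, every test function is obtained from one with regular semisimple support by applying an idempotent of the Bernstein center defined by $L$-parameters, and that these idempotents preserve matching.
\end{abstract}

\maketitle

\section{Introduction}

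\subsection{Motivation}
The purpose of this paper is to prove that endoscopic transfer of test functions exists in positive characteristic. In \cite{Dil23,Dil25}, Dillery constructed normalized transfer factors over local function fields and showed that they multiply to the adelic transfer factor. He used this framework to formulate the endoscopic character identities and Kottwitz's multiplicity formula. The character identities compare a test function on $G$ with a matching function on an endoscopic group. So does the stabilization of the trace formula, from which the multiplicity formula is expected to follow. Over function fields, however, matching functions have not been known to exist in general.

We first recall the problem. Let $F$ be a local field of characteristic $p>0$ and $G$ a connected reductive $F$-group. Let $\fe=(H,\cH,s,\xi)$ be an endoscopic datum with $z$-pair $(H_1,\xi_1)$. The $z$-pair determines a character $\lambda_1$ of $Z_1(F)$, where $Z_1=\ker(H_1\to H)$. Let $\Delta$ be a transfer factor. For $f\in C_c^\infty(G(F))$ and strongly $G$-regular $\delta\in H_1(F)$, put
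$$O^{\fe}_\delta(f)=\sum_\gamma\Delta(\delta,\gamma)O_\gamma(f),$$
the sum being over the conjugacy classes in $G(F)$ related to $\delta$. A function $f^H\in C_c^\infty(H_1(F),\lambda_1^{-1})$ \emph{matches} $f$ if $SO_\delta(f^H)=O^\fe_\delta(f)$ for all such $\delta$.

\begin{conj}[Langlands--Shelstad, \cite{LS}]\label{conj}
Every $f\in C_c^\infty(G(F))$ has a matching function.
\end{conj}

For $p$-adic fields this is a theorem of Waldspurger \cite{Wal} and Ng\^o \cite{Ngo}. Waldspurger descends to centralizers of semisimple elements, passes to their Lie algebras, and uses the Fourier transform. This method breaks down in small characteristic. There is no exponential map, and the Jordan decomposition need not be rational. There can be infinitely many classes of maximal tori, of unipotent elements and of elliptic endoscopic data, as happens for $\mathrm{SL}_2$ when $p=2$.

Gordon and Hales \cite{GH} deduced smooth matching in sufficiently large characteristic from characteristic zero by motivic integration. Their bound on $p$ is not effective. There are also results in type $A$, for example for inner forms of $\mathrm{GL}_n$ \cite{Bad} and for $\mathrm{SL}_2$ \cite{Lab}. The fundamental lemma, which concerns spherical functions and unramified data, was recently established for all $p$ by Bartling and Ito \cite{BI}. For general test functions the conjecture has remained open; see for instance \cite[\S3.10]{LM}. We prove:

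\begin{thm}\label{main}
Let $G$ be any connected reductive group over any local field $F$ of characteristic $p>0$.
\begin{enumerate}
\item Conjecture \ref{conj} holds for every endoscopic datum and every $z$-pair.
\item For each compact open subgroup $L\subset G(F)$ there is a compact open subgroup $L_H\subset H_1(F)$ such that every $L$-bi-invariant $f$ has an $L_H$-bi-invariant matching function.
\item For a given $f$, the function $O^\fe(f)$ is zero for all but finitely many equivalence classes of elliptic data $\fe$.
\end{enumerate}
\end{thm}

The case $s=1$ gives the transfer of stable orbital integrals from $G$ to its quasi-split inner form. Globally, we obtain matching functions for the adelic transfer factor of \cite{Dil25} (Corollary \ref{adelic}). We do not treat twisted endoscopy, and we do not prove the character identities or the multiplicity formula themselves.

Functions supported on strongly regular semisimple elements are easy to transfer, and we reduce to them. For an open subgroup $I$ of the inertia group of $F$, let $e_I$ be the idempotent of the Bernstein center which selects the representations whose Genestier--Lafforgue parameter is trivial on $I$. We prove two statements.
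\begin{enumerate}
\item[(A)] If $f=e_If$, then $f$ has the same orbital integrals as $e_I\varphi$ for some $\varphi$ with strongly regular support.
\item[(B)] If $\varphi$ and $\varphi^H$ have strongly regular support and match, then $e_I\varphi$ and $e_I\varphi^H$ match.
\end{enumerate}
Every $f$ is fixed by some $e_I$, and then $e_I\varphi^H$ matches $f$. No germ of an orbital integral at a singular element is ever analyzed.

Statement (B) is an instance of the compatibility between transfer and the stable Bernstein center predicted by Haines \cite{Hai}. We prove it by replacing $e_I$, in a global situation, with a Hecke operator at unramified places, to which the fundamental lemma applies. The passage from global to local identities follows the pattern of \cite{Hal,Wal}, and the use of multipliers to separate parts of the spectrum is inspired by \cite{BLZZ}. Statement (A) rests on two auxiliary facts: $e_I$ involves only finitely many Bernstein components, and characters are locally integrable. We include proofs of both.

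\subsection{Overview}
In \S2 we state the results on transfer factors and $L$-parameters that we use, and we globalize the local data. The main external inputs are the parametrizations of V.~Lafforgue and Genestier--Lafforgue, Dillery's product formula, and the fundamental lemma from the preprint \cite{BI}. In \S3 we prove the finiteness property of $e_I$. In \S4 we prove (B). In \S5 we prove (A) and deduce Theorem \ref{main} and its adelic version. Appendix A, which is independent of the rest, treats characters.

\subsection{Notation and terminology}
The letter $K$ denotes a global function field, with adele ring $\A$. We write $\Gamma_K$ and $W_K$ for its absolute Galois group and Weil group, and similarly for $F$. The residue field of $F$ has $q$ elements. Representations of groups over local fields are smooth and complex. For a compact open subgroup $L$, its probability Haar measure is $e_L$.

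We write $G^*$ for the quasi-split inner form of $G$, $G_\sr$ for the strongly regular semisimple locus, and $\chi\colon G\to\fc_G$ for the adjoint quotient. The center of the simply connected cover $G_\sco$ of the derived group is $Z_\sco$, and its cohomology is fppf cohomology. Kottwitz's description of the local and global Galois cohomology of reductive groups \cite{Kot84,Kot86} holds over function fields \cite{Tha,BK}, and we use it freely.

Let $X$ be the reduced building of $G$ over $F$. For an irreducible representation $(\pi,V)$ we put $V_\tau=V^{U_\tau^{(e)}}$, where $U^{(e)}_\tau$ is the Schneider--Stuhler group of the facet $\tau$ and $e$ is so large that the $V_\tau$ span $V$. The chain complex of $X$ with coefficients in $(V_\tau)$ is a resolution of $V$ \cite{SS}. More generally, the chain complex of a convex subcomplex $\Sigma$ is a resolution of $V(\Sigma)=\sum_{\tau\subset\Sigma}V_\tau$ \cite[Thm.~2.4]{MS10}.

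\section{Preliminaries}

\subsection{Transfer factors}
We use the transfer factors of \cite[\S\S6--7]{Dil23}, including the term $\Delta_{IV}$. Measures on the centralizers of related elements are taken to correspond. After translating $s$ by $Z(\wh G)$, we assume that $s\in Z(\wh H)^{\Gamma_F}$. We normalize class field theory in the same way in transfer factors, Satake parameters and $L$-parameters. The other conventions in use \cite{KS12} differ by inverting $s$ and, for unitary $\xi_1$, by complex conjugation, so the choice does not affect Theorem \ref{main}.

For $\gamma\in G_\sr(F)$ with centralizer $T$ and $\kappa\in\wh T^{\Gamma_F}$, put $O^\kappa_\gamma(f)=\sum_{\gamma'}\langle\inv(\gamma,\gamma'),\kappa\rangle O_{\gamma'}(f)$. Here $\gamma'$ runs over the conjugacy classes in the stable class of $\gamma$. We need the following facts.

\begin{enumerate}
\item[(T1)] On related pairs, $\Delta$ is nonzero and locally constant. It is stably invariant and $\lambda_1^{-1}$-equivariant in $\delta$. With the appropriate sign in the Tate--Nakayama pairing, $\Delta(\delta,\gamma')=\Delta(\delta,\gamma)\langle\inv(\gamma,\gamma'),s\rangle$.
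\item[(T2)] (\emph{Parabolic descent.}) If $\fe$ is not elliptic, it is an elliptic datum for a proper Levi subgroup of $G^*$. Either there are no related pairs, or this Levi subgroup corresponds to a Levi subgroup $M$ of $G$ and $O^\fe(f)$ is a constant multiple of $O^\fe(f_M)$. Here $f_M$ is the constant term. As in characteristic zero, this follows by choosing trivial $\chi$-data on the roots outside $M$.
\item[(T3)] (\emph{Product formula}, \cite[\S5.3]{Dil25}.) Let $G$, $\fe$ and the $z$-pair be defined over $K$, and assume that there is a related pair of rational elements. The local factors $\Delta_x$ can be normalized so that, for every related pair in $H_1(K)\times G(K)$, almost all of their values are $1$ and the product of their values is $1$. Their product on adelic points is the adelic factor $\Delta_\A$.
\item[(T4)] (\emph{Fundamental lemma}, \cite[Thm.~7.4]{BI}.) Suppose that $G$, $\fe$ and the $z$-pair are unramified over a local function field. Let $b$ be the homomorphism of spherical Hecke algebras dual to the map $\xi\circ\xi_1^{-1}$ on Satake parameters. For the unramified normalization of $\Delta$, the function $b(h)$ matches $h$ for every spherical $h$.
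\end{enumerate}
The statement in \cite{BI} has $H_1=H$. An unramified $z$-pair only twists $\Delta$ and $b$ by the same unramified character of $H_1$. The normalizations in (T3) and (T4) agree at almost all places. Indeed, applying (T4) to the unit element shows that the unramified factor of a fixed rational pair is $1$ almost everywhere.

The conjugation map $G/T\times(T\cap G_\sr)\to G$ is \'etale. So a locally constant class function on $G_\sr(F)$, whose support has compact image in the strongly regular part of $\fc_G(F)$, is the orbital integral of an element of $C_c^\infty(G_\sr(F))$ supported in the same set. Apply this to $H_1$. Since $\fc_H\to\fc_G$ is finite, (T1) gives:

\begin{lem}\label{regular}
Every $\varphi\in C_c^\infty(G_\sr(F))$ has a matching function with strongly $G$-regular support.
\end{lem}

\subsection{$L$-parameters}
Fix a prime $\ell\ne p$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\CC$.
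\begin{enumerate}
\item[(L1)] Each irreducible representation $\pi$ of $G(F)$ has a semisimple parameter $\cL(\pi)\colon W_F\to{}^LG$, which is trivial on an open subgroup of inertia. It is compatible with parabolic induction, central characters, twisting by characters, and restriction along homomorphisms inducing an isomorphism of adjoint groups. See \cite[Thms.~0.1, 8.1]{GL} and \cite[Thm.~I.9.6]{FS}; the two constructions agree by \cite{LH}.
\item[(L2)] For each cuspidal automorphic representation $\Pi$ of a connected reductive $K$-group $M$ there is a continuous $\ell$-adic parameter $\cL(\Pi)\colon W_K\to{}^LM$, which is unramified wherever $M$ and $\Pi$ are. Its restriction at any place $x$ has semisimplification $\cL(\Pi_x)$. See \cite[\S12]{Laf} and \cite{GL}; a general central character is handled by twisting.
\end{enumerate}
Here a parameter is called trivial on $I$ if it sends each $i\in I$ to $1\rtimes i$.

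Suppose that $Z_1$ acts on a local or cuspidal automorphic representation through $\lambda_1$. Then its parameter can be conjugated into $\xi_1(\cH)$, and composing with $\xi\circ\xi_1^{-1}$ gives a parameter for $G$, denoted $\xi_*\cL$. The torus $Z_1$ is induced, so the invariants in $\wh Z_1$ of any subgroup of the Weil group are connected. Hence $\xi_*\cL$ is well defined up to conjugacy, and its restriction to inertia depends only on that of $\cL$.

\begin{Def}
Let $I$ be an open subgroup of the inertia group of $F$ which is normal in $W_F$ and acts trivially on $\wh G$. Let $e_I$ be the idempotent of the Bernstein center of $G(F)$ which acts on $\pi$ by $1$ if $\cL(\pi)$ is trivial on $I$, and by $0$ otherwise. We define $e_I$ on $C_c^\infty(H_1(F),\lambda_1^{-1})$ in the same way, using $\xi_*\cL$.
\end{Def}

By (L1) the condition depends only on the Bernstein component, so $e_I$ exists. Every test function is fixed by $e_I$ once $I$ is small enough.

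\subsection{Globalization}
\begin{lem}\label{glob}
Let $F'/F$ be a finite Galois extension splitting $G^*$, with group $\Gamma'$. There are a Galois extension $K'/K$ of global function fields with group $\Gamma'$ and two places $v,u$ of $K$, at each of which its completion is $F'/F$, such that the following hold.
\begin{enumerate}
\item The group $G$ over $F=K_v$ extends to an inner form of the quasi-split $K$-group defined by the action of $\Gamma'$. This extension is quasi-split outside $\{v,u\}$.
\item If the quasi-split form of a connected reductive $K$-group $M$ splits over $K'$, then $\ker^1(K,M)=1$.
\item If moreover $M$ is quasi-split, then $M(K)$ is dense in $M(K_v)\times M(K_u)$.
\end{enumerate}
\end{lem}

\begin{proof}
Krasner's lemma and passage to a decomposition field give an extension with one such place. After a base change in which that place splits, there are three of them, say $v,u,u'$.

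For (1), use the exact sequence $H^1(K,G^*_\ad)\to\bigoplus_xH^1(K_x,G^*_\ad)\to\pi_1(G^*_\ad)_{\Gamma'}$. The summand at $u$ maps bijectively to the last term.

For (2), it suffices to show that $\ker^1(K,Z(\wh M))=0$. A locally trivial class dies over $K'$ by Chebotarev's theorem. It therefore comes from $\Gamma'$ and is detected at $v$.

For (3), the big cell reduces us to a torus $T$ split by $K'$. Write $T=T_2/T_3$, where $T_2$ and $T_3$ are tori split by $K'$ and $T_2$ is induced. The Tate--Nakayama sequence and the place $u'$ show that $H^1(K,T_3)$ surjects onto $H^1(K_v,T_3)\oplus H^1(K_u,T_3)$. So $T(K_v\times K_u)$ is generated by $T(K)$ and the image of $T_2(K_v\times K_u)$. Finally, $T_2$ satisfies weak approximation.
\end{proof}

\begin{lem}\label{hasse}
Let $\fe$ be an endoscopic datum for a $K$-group $G$, and let $\delta\in H(K)$ be strongly $G$-regular. Suppose that $\delta$ is related to an element of $G(K_x)$ for every $x$, and that this element is elliptic for some $x$. Then $\delta$ is related to an element of $G(K)$.
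\end{lem}

\begin{proof}
Embed the centralizer $T$ of $\delta$ admissibly in $G^*$ over $K$ \cite[\S5.1]{Dil25}. Let $z\in H^1(K,G^*_\ad)$ be the class of $G$. We know that $z$ comes from $T_\ad$ everywhere locally, and we must show that it does so globally. The class $\partial z\in H^2(K,Z_\sco)$ has locally trivial image in $H^2(K,T_\sco)$. Since $T_\sco$ is anisotropic at some place, $\ker^1(K,X^*(T_\sco))$ vanishes, and so does its dual $\ker^2(K,T_\sco)$. Thus $\partial z=\partial t$ for some $t\in H^1(K,T_\ad)$. By Harder's vanishing theorem for simply connected groups, $\partial$ is injective on $H^1(K,G^*_\ad)$. Hence $z$ is the image of $t$.
\end{proof}

\section{The idempotents $e_I$}
This section proves the following finiteness statement.

\begin{prop}\label{finite}
The idempotent $e_I$ is nonzero on only finitely many Bernstein components of $G(F)$.
\end{prop}

Globalization with controlled ramification was used to study local parameters in \cite{GHS}. Here we use it to express the formal degree of a supercuspidal representation through finitely many values of its character.

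\subsection{Reduction to simply connected groups}
By (L1) it suffices to prove, for every $G$ and every small $I$, that the supercuspidal $\pi$ with $\cL(\pi)$ trivial on $I$ are finite in number up to unramified twist. Inflation to a $z$-extension is finite-to-one on such twist classes. So we may assume that the derived group $G'$ is simply connected. Put $G_{\mathrm{ab}}=G/G'$, so that $G(F)/G'(F)=G_{\mathrm{ab}}(F)$.

The restriction of $\pi$ to $G'(F)$ is a finite sum of supercuspidal representations \cite{Sil}, whose parameters are trivial on $I$. Suppose that $\pi$ and $\pi'$ share a constituent. An eigenvector of $G_{\mathrm{ab}}(F)$ in the finite-dimensional space $\Hom_{G'(F)}(\pi,\pi')$ then gives $\pi'\cong\pi\otimes\omega$ for a character $\omega$. If $\cL(\pi)$ and $\cL(\pi')$ are trivial on $I$, so is the parameter of $\omega$. By class field theory for tori, there are finitely many such $\omega$ up to unramified twist.

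For the rest of this section we may therefore assume that $G$ is semisimple and simply connected.

\subsection{Formal degrees and character values}
Fix an alcove $C\subset X$, and give its stabilizer $G_C$ volume $1$. A supercuspidal representation $(\pi,V)$ is projective. Applying the trace $f\mapsto f(1)$ to its Schneider--Stuhler resolution gives the formal degree:
\begin{equation}\label{degree}
0<d(\pi)=\sum_{\tau\subset\overline C}(-1)^{\dim\tau}\frac{\dim V_\tau}{[G_\tau:G_C]}.
\end{equation}

\begin{lem}\label{degreefinite}
For each $B$, only finitely many supercuspidal $\pi$ have $d(\pi)\le B$.
\end{lem}

\begin{proof}
Let $L\subset G_C$ be an open pro-$p$ subgroup, and let $L'\subset L$ be open. By Zariski density, the span of the spaces $(\Ad(g)-1)\fg$ for $g\in L'$ contains $[\fg,\fg]$ and, after extension of scalars, the root spaces. The coroots span a Cartan subalgebra because $G$ is simply connected, so this span is $\fg$. Thus $(y_i)\mapsto\prod_i[g_i,y_i]$ is submersive at the identity for suitable $g_i\in L'$. It follows that $L'$ has finite abelianization, and so has finitely many open subgroups of index $p$. By induction, $L$ has finitely many open subgroups of each index.

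Every irreducible representation of $L$ is induced from a character of an open subgroup. Hence their dimensions are powers of $p$, and there are finitely many of each dimension.

Let $N$ be a common multiple of the indices in \eqref{degree}, and choose $p^k>NB$. If $d(\pi)\le B$, then the positive integer $Nd(\pi)$ is not divisible by $p^k$. Hence some $\dim V_\tau$ is not divisible by $p^k$, and $V$ contains an irreducible representation of $L$ of dimension less than $p^k$. So $V$ has a nonzero vector fixed by an open subgroup depending only on $B$. This leaves finitely many supercuspidal $\pi$.
\end{proof}

Let $f_\pi(g)=d(\pi)\overline{\langle\pi(g)y,y\rangle}$ for a unit vector $y\in V$. Its trace is $1$ on $\pi$ and $0$ on all other irreducible representations. For $\gamma\in G_\sr(F)$, the orbital integral $O_\gamma(f_\pi)$ is zero unless $\gamma$ is elliptic. In that case it is $\overline{\Theta_\pi(\gamma)}$, when the centralizer has volume $1$ \cite{HC70}.

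\begin{lem}\label{bound}
For a fixed elliptic $\gamma\in G_\sr(F)$, the numbers $\Theta_\pi(\gamma)$ are bounded as $\pi$ runs over the supercuspidal representations.
\end{lem}

\begin{proof}
Let $T$ be the centralizer of $\gamma$. Choose an open subgroup $T_1\subset T(F)$ with $\gamma T_1\subset G_\sr(F)$, which fixes pointwise a ball whose interior contains the bounded set $X^\gamma$. By convexity, $X^{\gamma t}=X^\gamma$ for $t\in T_1$. Proposition \ref{integrable} gives a finite expansion in characters $\theta$ of $T_1$:
$$\Theta_\pi(\gamma t)=\sum_\theta n_\theta\,\theta(t),\qquad n_\theta=\sum_{\tau\subset X^\gamma}(-1)^{\dim\tau}\tr(\gamma\mid V_\tau[\theta]).$$
The $n_\theta$ are cyclotomic integers.

By the same proposition, the Weyl integration formula applies to $\tr\pi(f_\pi)=1$. Its terms are integrals of $|\Theta_\pi|^2$ over elliptic tori, and so are nonnegative. Keeping only $\gamma T_1$, we get $\sum_\theta|n_\theta|^2\le B$ with $B$ independent of $\pi$. An automorphism of $\CC$ carries $\pi$ to another supercuspidal representation, so this bound also holds for every Galois conjugate of the family $(n_\theta)$. The mean of $|n|^2$ over the conjugates of a nonzero algebraic integer $n$ is at least $1$. Hence at most $B$ of the $n_\theta$ are nonzero, and $|\Theta_\pi(\gamma)|\le B$ by Cauchy--Schwarz.
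\end{proof}

\subsection{An Euler characteristic}
Extend $G$ to $K$ as in Lemma \ref{glob}. Choose four further places $w,x_1,x_2,x_3$ which split in $K'$, with $\deg x_1=\deg x_2$. The group $G$ is split at these places. Let $U=\prod_{x\ne v,w}U_x$ be a compact open subgroup such that $U_{x_1}=\Iw$ is an Iwahori subgroup, $U_{x_2}$ is hyperspecial, and $U_{x_3}$ is pro-$p$. The finite subgroups of $\Lambda=G(K)\cap U$ are then $p$-groups. By strong approximation, $\Lambda$ is dense in $G(K_v)$ and
$$G(K)\backslash G(\A)/U=\Lambda\backslash(G(K_v)\times G(K_w)).$$

Let $Y$ be the building at $w$. Let $f_\EP=\sum_\sigma(-1)^{\dim\sigma}e_{G_\sigma}$, the sum being over the faces of an alcove of $Y$. Let $R$ be the regular representation on $L^2(G(K)\backslash G(\A))$. A function with component $f_\pi$ at $v$ acts through the projection to a space of cusp forms of fixed level. Such a space is finite-dimensional and consists of compactly supported functions.

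\begin{lem}\label{euler}
There is a constant $c\neq0$ such that $\tr R(f_\pi\otimes f_\EP\otimes e_U)=c\,d(\pi)$ for every supercuspidal $\pi$.
\end{lem}

\begin{proof}
The argument extends Serre's treatment of the Steinberg module in rank one \cite[II.2.9]{Ser80}. We write $\EP(\Lambda,-)$ for the Euler characteristic of group homology.

\emph{Step 1.} For a facet $\sigma$ of $Y$, the stabilizer $\Lambda_\sigma$ is discrete in $G(K_v)$. The module $V$ is a summand of $\CC[G(K_v)/L]$ for some compact open $L$, so it is projective over $\CC[\Lambda_\sigma]$. The dual of $V_{\Lambda_\sigma}$ is $\Hom_{G(K_v)}(V,C^\infty(\Lambda_\sigma\backslash G(K_v)))$, and the resulting automorphic functions are cuspidal. So the trace in question equals
$$\sum_{\sigma\in\Lambda\backslash Y}(-1)^{\dim\sigma}\dim V_{\Lambda_\sigma}=\EP(\Lambda,V).$$

Let $\mathcal T$ be the Tits building of $G$ over $K$. Let $\mathcal B$ be its augmented chain complex, with $\mathcal B_0=\CC$. For $j>0$, the module $\mathcal B_j\otimes V$ is a sum of modules induced from the restriction of $V$ to groups $\Lambda\cap P$, with $P$ a proper parabolic $K$-subgroup. If $N$ is the unipotent radical of $P$, then $\Lambda\cap N$ is locally finite and is dense in $N(K_v)$. As $V$ is supercuspidal, $H_*(\Lambda\cap N,V)=0$, and hence $H_*(\Lambda\cap P,V)=0$. Therefore $\EP(\Lambda,V)=\EP(\Lambda,\mathcal B\otimes V)$.

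\emph{Step 2.} Let $\Lambda'$ have finite index in the stabilizer $\Lambda_\tau$ of a facet $\tau$ of $X$. It is a lattice in $G(K_w)$. Let $Y'\subset Y$ be the subcomplex of facets with nontrivial stabilizer in $\Lambda'$. We claim that $Y'$ and $\mathcal T$ are joined by $\Lambda'$-equivariant maps which are homotopy equivalences.

Let $\mathcal S$ be the poset of nontrivial finite subgroups of $\Lambda'$. Consider the relation ``$Q$ fixes $\sigma$'' between $\mathcal S$ and $Y'$, and the relation ``$Q\subset P$'' between $\mathcal S$ and $\mathcal T$. By \cite[Cor.~1.8]{Qui}, it suffices to show that their fibers are contractible. There are four kinds.
\begin{itemize}
\item The $Q\in\mathcal S$ which fix $\sigma$ have a largest member.
\item The set $Y^Q$ is nonempty and convex.
\item The fixed set $\mathcal T^Q$ is convex. Since $[K:K^p]=p$ and $G$ is simply connected, Gille's theorem \cite{Gil} says that the $p$-group $Q$ lies in the unipotent radical of a parabolic $K$-subgroup. No opposite of that parabolic subgroup contains $Q$. So $\mathcal T^Q$ is contractible by \cite[Thm.~2.1]{Ser05}.
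\item By Quillen's fiber lemma, the poset of nontrivial finite subgroups of $\Lambda'\cap P$ is homotopy equivalent to that of its nontrivial locally finite subgroups. The latter is contracted by $Q\subset Q(\Lambda'\cap N)\supset\Lambda'\cap N$.
\end{itemize}
This proves the claim. As $Y$ is contractible, $\mathcal B$ is quasi-isomorphic over $\CC[\Lambda']$ to the relative chain complex $C_*(Y,Y')$.

\emph{Step 3.} The sum $\sum_{\sigma\in\Lambda'\backslash Y}|\Lambda'_\sigma|^{-1}$ converges, so there are finitely many free orbits of facets. Hence $C_*(Y,Y')$ is a bounded complex of free $\CC[\Lambda']$-modules of finite rank. It follows that $\EP(\Lambda',\mathcal B)$ is the signed number of free orbits, and that it is multiplied by the index on passing to a subgroup of finite index. Also $\EP(\Lambda',\mathcal B\otimes E)=\EP(\Lambda',\mathcal B)\dim E$ for every finite-dimensional module $E$.

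Take a decreasing sequence of normal subgroups $\Lambda_n\subset\Lambda'$ of finite index with trivial intersection. Then
$$\EP(\Lambda',\mathcal B)=\frac{\EP(\Lambda_n,\mathcal B)}{[\Lambda':\Lambda_n]}=\sum_{\substack{\sigma\in\Lambda'\backslash Y\\ \Lambda'_\sigma\cap\Lambda_n=1}}\frac{(-1)^{\dim\sigma}}{|\Lambda'_\sigma|}.$$
As $n\to\infty$, the right side tends to the covolume of $\Lambda'$ for the Euler--Poincar\'e measure of $G(K_w)$. That measure is nonzero \cite{Ser71}, so $\EP(\Lambda',\mathcal B)\ne0$.

Finally, use the resolution of $V$, Shapiro's lemma, and the density of $\Lambda$ in $G(K_v)$, which gives $[\Lambda_\tau:\Lambda_C]=[G_\tau:G_C]$. By \eqref{degree},
\[
\EP(\Lambda,\mathcal B\otimes V)=\sum_{\tau\subset\overline C}(-1)^{\dim\tau}\EP(\Lambda_\tau,\mathcal B)\dim V_\tau=\EP(\Lambda_C,\mathcal B)\,d(\pi).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{finite}}
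Let $\mathcal P$ be the set of cuspidal representations $\Pi$ of $G(\A)$ such that $\cL(\Pi_v)$ is trivial on $I$, and such that $\Pi$ has nonzero vectors fixed by $U$ and by an Iwahori subgroup at $w$.

\begin{lem}\label{replace}
There is a function $f'$ on $G(K_{x_1})\times G(K_{x_2})$, bi-invariant under $\Iw\times U_{x_2}$ and supported in $G_\sr(K_{x_1})\times G(K_{x_2})$, which has the same trace as $e_\Iw\otimes e_{U_{x_2}}$ on $\Pi_{x_1}\otimes\Pi_{x_2}$ for all $\Pi\in\mathcal P$.
\end{lem}

\begin{proof}
Choose a self-dual representation $r$ of $\wh G\rtimes\Gamma'$ having a regular weight. For $\Pi\in\mathcal P$, the representation $r\circ\cL(\Pi)$ is unramified outside a fixed finite set. At each place of that set, a fixed open subgroup of inertia acts unipotently, by (L1) and (L2). So the Swan conductors are bounded. By Deligne's finiteness theorem \cite[Thm.~2.1]{EK}, the irreducible constituents of $r\circ\cL(\Pi)$ belong to a finite list, up to twists by characters $\alpha^{\deg}$.

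Let $t_i$ be the semisimple Frobenius class of $\cL(\Pi)$ at $x_i$. Since $\deg x_1=\deg x_2$, there is a finite set $\mathcal R\subset\CC^\times$, independent of $\Pi$, such that every eigenvalue of $r(t_1)$ is an element of $\mathcal R$ times an eigenvalue of $r(t_2)$. Define spherical functions $h_j$ at $x_2$ by their Satake transforms:
$$\prod_{\beta\in\mathcal R}\det(1-\beta Z\,r(t))=1-\sum_{j\ge1}\wh h_j(t)Z^j.$$

Let $TN$ be a Borel subgroup at $x_1$ adapted to $\Iw$. Let $a\in T(K_{x_1})$ be the value at a uniformizer of a regular weight of $r$, chosen in its Weyl orbit so that $a$ contracts $N$. Let $\psi$ run, with multiplicity, over the unramified characters in the normalized Jacquet module of $\Pi_{x_1}$. There are $\dim\Pi_{x_1}^\Iw$ of them. Each $\psi(a)^{-1}$ is an eigenvalue of $r(t_1)$, so $\sum_{j\geq 1}\wh h_j(t_2)\psi(a)^j=1$.

By Lemma \ref{casselman}, for $j\ge1$ a fixed multiple $f_j$ of $e_\Iw a^je_\Iw$ has trace $\sum_\psi\psi(a)^j$. By the same lemma, its support consists of conjugates of elements of $a^jT(O_{x_1})$, and these are strongly regular. Take $f'=\sum_jf_j\otimes h_j$.
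\end{proof}

\begin{lem}\label{simple}
Let $f=\bigotimes f_x$, where $f_v=f_\pi$, $f_w=f_\EP$, and $f_{x_1}$ has strongly regular support. Then
$$\tr R(f)=\sum_\gamma\vol(G_\gamma(K)\backslash G_\gamma(\A))\,O_\gamma(f),$$
the sum being over the elliptic conjugacy classes in $G_\sr(K)$.
\end{lem}

\begin{proof}
The trace is the integral of $\sum_{\gamma\in G(K)}f(y^{-1}\gamma y)$. Fix a compact open set $\omega\subset\fc_G(K_w)$ containing the image of the support of $f_\EP$. Only finitely many $a\in\fc_G(K)$ lie in $\omega$ at $w$ and in the image of the support of $f_x$ at all other $x$. After decomposing $f_{x_1}$ by a partition of $\fc_G(K_{x_1})$, we may assume that there is just one such $a$. It is strongly regular. If its stable class is elliptic, the usual unfolding converges absolutely and gives the formula.

Suppose that it is not elliptic. The linear form $\phi\mapsto\tr R(\phi\otimes f^w)$ on $C_c^\infty(\chi^{-1}(\omega))$ is invariant under conjugation. It depends only on the restriction of $\phi$ to $\chi^{-1}(a)(K_w)$, which is a finite union of closed non-elliptic orbits. So it is a linear combination of their orbital integrals. These vanish on $f_\EP$. Indeed, the trace of $f_\EP$ on a representation is the Euler characteristic of $\mathrm{Ext}^*(\mathbf 1,-)$. On a family of properly induced representations this is constant and generically zero. So the proper constant terms of $f_\EP$ have zero traces, and hence zero orbital integrals by the spectral density theorem \cite{HL}.
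\end{proof}

Now let $\pi$ be supercuspidal with $\cL(\pi)$ trivial on $I$. By Lemma \ref{replace}, we may substitute $f'$ at $x_1,x_2$ in Lemma \ref{euler} without changing the trace. Lemma \ref{simple} then gives
$$c\,d(\pi)=\sum_\gamma c_\gamma\,\overline{\Theta_\pi(\gamma)},$$
where $\gamma$ runs over the classes in $G_\sr(K)$ which are elliptic at $v$, and the $c_\gamma$ do not depend on $\pi$. The elliptic elements of $G(F)$ have relatively compact image in $\fc_G(F)$, and the test function away from $v$ is fixed. So only finitely many $c_\gamma$ are nonzero. By Lemma \ref{bound}, $d(\pi)$ is bounded, and Lemma \ref{degreefinite} completes the proof. \qed

\section{Matching and the idempotents $e_I$}
In this section $\fe$ is elliptic. Our aim is statement (B).

\begin{prop}\label{commute}
Let $\varphi\in C_c^\infty(G_\sr(F))$, and let $\varphi^H$ match $\varphi$. Then $e_I\varphi^H$ matches $e_I\varphi$.
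\end{prop}

\subsection{Global data}
The group $\xi(\cH)$ centralizes $s$, so it contains $1\rtimes W_{F_1}$ for some finite Galois extension $F_1$ splitting $G^*$ and $H_1$. On this subgroup, $\xi_1$ is given by a $W_F$-equivariant homomorphism to $Z(\wh H_1)$. This homomorphism has finite image on inertia, and it sends some power of a Frobenius element into $Z(\wh H_1)^{\Gamma_F,\circ}$. After twisting $\xi_1$ by an unramified cocycle, we may assume that its image is finite. The twist only multiplies $\Delta$ and $\varphi^H$ by an unramified character. A similar adjustment of the image of Frobenius gives a splitting of $\cH$ which factors through a finite quotient.

Thus there is a finite Galois extension $F'/F$, with group $\Gamma'$, such that $\xi$ and $\xi_1$ are inflated from embeddings of a split extension of $\Gamma'$ by $\wh H$ into $\wh G\rtimes\Gamma'$ and $\wh H_1\rtimes\Gamma'$.

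Apply Lemma \ref{glob}, and inflate these data along $W_K\to\Gamma'$. We obtain $G$, $\fe$, a $z$-pair and an automorphic character $\lambda_1$ over $K$. The datum is elliptic over $K$, at $v$ and at $u$. The maximal split central tori of $G$ and $H$ are the same torus $A$, both over $K$ and over $K_u$.

By weak approximation, some strongly $G$-regular element of $H(K)$ is elliptic at $v$ and $u$. Elliptic tori transfer to all local inner forms, and $G$ is quasi-split elsewhere. So Lemma \ref{hasse} provides a related pair of rational elements, and we may normalize the local factors as in (T3).

Call a finite set $S$ of places \emph{large} if it contains $v$ and $u$, and if outside $S$ the extension $K'/K$ and all the data are unramified and (T4) holds for $\Delta_x$. For such $S$, let $\TT$ be the restricted tensor product of the spherical Hecke algebras of $G(K_x)$ for $x\notin S$. For test functions on $G(\A)$ and $H_1(\A)$, consider the kernels
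$$k_f(y,y')=\sum_{\gamma\in G(K)}f(y^{-1}\gamma y'),\qquad k_{f^H}(y,y')=\sum_{\delta\in Z_1(K)\backslash H_1(K)}f^H(y^{-1}\delta y').$$

\subsection{Replacing $e_I$ by a Hecke operator}
We let $e_I$ act at the place $v$.

\begin{lem}\label{hecke}
Let $S$ be large, and let $f_S$ and $f^H_S$ be test functions at the places of $S$. There is $h\in\TT$ such that
$$k_{f_S\otimes h}=k_{e_If_S\otimes1}\qquad\text{and}\qquad k_{f^H_S\otimes b(h)}=k_{e_If^H_S\otimes1}.$$
\end{lem}

\begin{proof}
Fix levels, hyperspecial outside $S$, under which the two functions are bi-invariant. The kernels are locally constant. So it suffices to find $h$ acting as $e_I$ on the vectors of these levels in $L^2(G(K)\backslash G(\A))$ and, through $b$, in $L^2(H_1(K)\backslash H_1(\A),\lambda_1)$.

Pseudo-Eisenstein series span dense subspaces of both \cite[II.1.12]{MW}. They are equivariant images of spaces of regular sections of families $\psi\mapsto\Ind(\Pi\otimes\psi)$. Here $\Pi$ is a cuspidal representation of a Levi subgroup $M$, and $\psi$ runs over a complex torus $\mathcal X$ of characters of $M(\A)/M(\A)^1$. In the case of $H_1$, the group $Z_1(\A)$ acts through $\lambda_1$. At our levels, only finitely many families occur. By (L1), $e_I$ acts on each family by a constant $0$ or $1$, which we call its type. We need $h$ to act on each family by its type.

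The action of $\TT$ on a family is a homomorphism $\TT\to\mathcal O(\mathcal X)$. It makes $\mathcal O(\mathcal X)$ a finite module, even over the Hecke algebra at a single place. So every maximal ideal containing the kernel is the kernel of evaluation at some $\psi$.

We claim that the kernels attached to two families of different types are comaximal. If not, a member of the first and a member of the second have the same eigenvalues on $\TT$. Let $\cL_1,\cL_2\colon W_K\to\wh G\rtimes\Gamma'$ be the parameters given by (L2), to which we apply $\xi_*$ in the case of $H_1$. Let $r$ be a faithful representation of $\wh G\rtimes\Gamma'$. Then $r\circ\cL_1$ and $r\circ\cL_2$ have the same Frobenius characteristic polynomials outside $S$. By Chebotarev's theorem they have the same semisimplification. (For Weil group representations, first separate the constituents according to the $\ell$-adic absolute value of the twist which makes them Galois representations.) But by (L2), $r\circ\cL_i(I)$ is unipotent if and only if the type is $1$. This contradiction proves the claim.

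The Chinese remainder theorem now gives $h$.
\end{proof}

\subsection{The geometric sides}\label{geom}
Fix a strongly $G$-regular $\delta_0\in H_1(K)$ which is elliptic at $u$. Let $T_0\subset H$ be the centralizer of its image. The element $\delta_0$ is related to an element of $G(K_x)$ for every $x\ne v$.

For $x\ne v$, let $\Omega_x\subset T_0(K_x)$ be a compact open neighborhood of the image of $\delta_0$ which consists of strongly $G$-regular elements and injects into $\fc_G(K_x)$. Let $\eta$ be a nowhere vanishing, locally constant, $\lambda_1^{-1}$-equivariant function on the preimage of $\Omega_x$ in $H_1(K_x)$. We say that $f_x$ is \emph{adapted} if it is supported on the elements related to $\Omega_x$, and if $\Delta_x(\delta,\gamma)O_\gamma(f_x)=\eta(\delta)$ for all $\delta$ above $\Omega_x$ and all $\gamma$ related to $\delta$. Adapted functions exist by \S2.1, and they satisfy $O^\fe_{\delta_0}(f_x)\ne0$.

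Fix an adapted $f_u$. Choose $f^H_u$ supported on the stable conjugates of the elements above $\Omega_u$, with orbital integrals constant on stable classes, such that $SO_\delta(f_u^H)=O^\fe_\delta(f_u)$ for $\delta$ above $\Omega_u$. We do not require this identity for other $\delta$.

Let $f$ and $f^H$ be factorizable functions with these components at $u$. Only elliptic strongly regular elements contribute to the diagonals of their kernels. So
$$J_G(f)=\int_{A(\A)G(K)\backslash G(\A)}k_f(y,y)\,dy,\qquad J_H(f^H)=\int_{A(\A)H(K)\backslash H(\A)}k_{f^H}(y,y)\,dy$$
are finite sums of orbital integrals. We rearrange them by the method of Langlands and Kottwitz \cite{Kot86}.

Fix an embedding $K^s\subset K_u^s$ of separable closures. Identify $T_0$ admissibly over $K^s$ with the universal maximal torus $\mathbf T$ of $G^*$. Then $\Omega_u\subset\mathbf T(K_u^s)$, $s\in\wh{\mathbf T}$, and the Weyl group $W_H$ is a subgroup of the Weyl group $W$ of $G$. The Galois action on $T_0$ is given by a homomorphism $\rho_0\colon\Gamma_K\to W\rtimes\Gamma'$. The group $\mathcal W_H=W_H\rho_0(\Gamma_K)$ fixes $s$, and $\mathcal W_H\cap W=W_H$.

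Consider the points $a\in\fc_G(K)$ which lie in the image of $\Omega_u$. Each has a unique preimage in $\Omega_u$. That preimage belongs to $\mathbf T(K^s)$, and it is rational for a unique twisted action $\rho_a\colon\Gamma_K\to W\rtimes\Gamma'$. We have $\rho_a=\rho_0$ on $\Gamma_{K_u}$. Let $T_a$ be the resulting $K$-torus. It is identified with the centralizer of any $\gamma\in G(K)$ above $a$.

Call $a$ \emph{endoscopic} if $\rho_a(\Gamma_K)\subset\mathcal W_H$. Since $\Gamma_K=\Gamma_{K'}\Gamma_{K_u}$, this is equivalent to $\rho_a(\Gamma_{K'})\subset W_H$. As $H$ is quasi-split, every strongly regular point of $\fc_H(K)$ lifts to $H(K)$ (Steinberg, Borel--Springer and Kottwitz; see \cite[\S3.1]{BHT}). So the endoscopic $a$ correspond bijectively to the stable classes in $H(K)$ which meet $\Omega_u$ at $u$. Let $\delta_a\in H_1(K)$ lift a member of the class corresponding to $a$.

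Call $a$ \emph{stray} if it is not endoscopic, lies below some $\gamma_a\in G(K)$, and satisfies $s\in\wh T_a^{\Gamma_K}$. Put $n_G=|\pi_0(Z(\wh G)^{\Gamma'})|$, define $n_H$ likewise, and put
$$m_a=\vol\bigl(A(\A)T_a(K)\backslash T_a(\A)\bigr)\,\frac{|\ker^1(K,T_a)|}{|\pi_0(\wh T_a^{\Gamma_K})|}>0.$$

\begin{lem}\label{expansion}
We have
\begin{align*}
n_G^{-1}J_G(f)&=\sum_{a\text{ endoscopic}}m_a\prod_xO^\fe_{\delta_a}(f_x)+\sum_{a\text{ stray}}m_a\prod_xO^s_{\gamma_a}(f_x),\\
n_H^{-1}J_H(f^H)&=\sum_{a\text{ endoscopic}}m_a\prod_xSO_{\delta_a}(f^H_x).
\end{align*}
\end{lem}

\begin{proof}
Let $\gamma\in G(K)$ lie above $a$, and write $T=T_a$. Since $\ker^1(K,G)=1$, the conjugacy classes in the stable class of $\gamma$ correspond to the elements of $H^1(K,T)$ which die in every $H^1(K_x,G)$. The image of $H^1(K,T)$ in $\bigoplus_xH^1(K_x,T)$ is the annihilator of $\pi_0(\wh T^{\Gamma_K})$. By Fourier inversion, the contribution of $a$ to $J_G(f)$ is
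$$m_a\sum_{\kappa\in\pi_0(\wh T^{\Gamma_K})}\prod_xO^\kappa_\gamma(f_x).$$

By (T1), $O_{\gamma'}(f_u)$ is proportional to $\langle\inv(\gamma,\gamma'),s\rangle^{-1}$. So the factor at $u$ vanishes unless $\kappa\in sZ(\wh G)^{\Gamma'}$. Here we use that $T$ is elliptic at $u$ and that $\Gamma_{K_u}$ surjects onto $\Gamma'$. Such $\kappa$ exist exactly when $s\in\wh T^{\Gamma_K}$. There are then $n_G$ of them, and each gives $\prod_xO^s_\gamma(f_x)$.

If $a$ is endoscopic, this product equals $\prod_xO^\fe_{\delta_a}(f_x)$ by (T1) and (T3). If $a$ is endoscopic but lies below no element of $G(K)$, then $\prod_xO^\fe_{\delta_a}(f_x)=0$ by Lemma \ref{hasse}. This proves the first formula.

The same computation applies to $H$. There the factor at $u$ vanishes unless $\kappa\in Z(\wh H)^{\Gamma'}$, which gives the second formula.
\end{proof}

To remove the stray terms, lift the image of $s$ in $\wh G_\ad$ to an element $s_\sco$ of the simply connected cover $\wh G_\sco$. If $s\in\wh T_a^{\Gamma_K}$, then
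$$c_a(g)=\rho_a(g)(s_\sco)\,s_\sco^{-1}$$
is a cocycle of $\Gamma_K$ with values in $Z(\wh G_\sco)=X^*(Z_\sco)$. Its restriction to $\Gamma_{K'}$ is a homomorphism. By Steinberg's connectedness theorem, the stabilizer of $s_\sco$ in $W$ is $W_H$. Thus this homomorphism is trivial if and only if $a$ is endoscopic. The next lemma uses the argument of \cite[Prop.~7.5]{Kot86}.

\begin{lem}\label{stray}
Let $a$ be stray, let $x$ lie outside some large set, and suppose that $O^s_{\gamma_a}(f_x)\neq0$.
\begin{enumerate}
\item If $f_x$ is spherical, then $c_a|_{\Gamma_{K'}}$ is unramified above $x$.
\item If $x$ splits in $K'$ and $f_x$ is adapted, then $c_a|_{\Gamma_{K'}}$ is trivial on the decomposition groups above $x$.
\end{enumerate}
\end{lem}

\begin{proof}
For $g\in G_\ad(K_x)$, the class $\inv(\gamma_a,g\gamma_ag^{-1})$ is the image of $\partial g\in H^1(K_x,Z_\sco)$. By functoriality of local duality, conjugating $f_x$ by $g$ multiplies $O^s_{\gamma_a}(f_x)$ by $\langle\partial g,c_a\rangle^{\pm1}$.

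In (1), $f_x$ is invariant under $G_\ad(O_x)$, which maps onto $H^1(O_x,Z_\sco)$. The annihilator of this subgroup consists of the unramified classes \cite[III.7]{Mil}.

In (2), the cocycle attached to $\rho_0$ is trivial on $\Gamma_{K'}$, and hence at $x$. By (T1), $\Delta_x(\delta,\cdot)$ is therefore invariant under $G_\ad(K_x)$ for $\delta$ above $\Omega_x$. So are the orbital integrals of $f_x$. As $G_\ad(K_x)$ maps onto $H^1(K_x,Z_\sco)$, the class of $c_a$ at $x$ is trivial.
\end{proof}

\subsection{Proof of Proposition \ref{commute}}
Both $SO_\delta(e_I\varphi^H)$ and $O^\fe_\delta(e_I\varphi)$ are locally constant on the strongly $G$-regular set. By Lemma \ref{glob}(3), it suffices to compare them at an element $\delta_0$ as in \S\ref{geom}. Let $a_0$ be its image in $\fc_G(K)$. We make four choices, in order.

First, choose a large set $S_0$ outside of which the unit of the Hecke algebra has nonzero stable orbital integral at $\delta_0$. Put $f_v=\varphi$, and let $f_x$ be adapted for $x\in S_0\setminus\{v\}$. For each $x\in S_0$, the centralizers of the elements in the support of $f_x$ split over a fixed finite Galois extension $E_x/K_x$. Let $\mathcal E$ be the set of nontrivial homomorphisms $\Gamma_{K'}\to Z(\wh G_\sco)$ which are unramified outside $S_0$, and which become trivial over $E_x$ at the places above each $x\in S_0$. Their conductors are bounded, so $\mathcal E$ is finite by class field theory.

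Second, for each $c\in\mathcal E$ choose a place outside $S_0$ which splits in $K'$ and above which $c$ is nontrivial on some decomposition group. This is possible by Chebotarev's theorem. Add these places to $S_0$ to form $S$, and let $f_x$ be adapted at each of them.

For any pure tensor $h\in\TT$, the function $f_S\otimes h$ now has no nonzero stray term. Indeed, for such a term Lemma \ref{stray} would first show that $c_a|_{\Gamma_{K'}}\in\mathcal E$. Part (2) of that lemma would then contradict the choice of the added places. This remains true if we shrink $\Omega_u$.

Put $f^H_v=\varphi^H$, and let $f^H_u$ be as in \S\ref{geom}. At the other places of $S$, let $f^H_x$ match $f_x$, using Lemma \ref{regular}. By Lemma \ref{expansion} and (T4),
\begin{equation}\label{comparison}
n_G^{-1}J_G(f_S\otimes h)=n_H^{-1}J_H(f^H_S\otimes b(h))\qquad\text{for all }h\in\TT.
\end{equation}

Third, only finitely many rational points of $\fc_G$ and $\fc_H$ lie in the images of the supports of $e_If_S\otimes1$ and $e_If^H_S\otimes1$. Shrink $\Omega_u$, restricting $f_u$ and $f^H_u$ accordingly, until only $a_0$ can contribute to the expansions of Lemma \ref{expansion} for these two functions.

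Fourth, choose $h$ as in Lemma \ref{hecke}. Then \eqref{comparison} becomes
$$m_{a_0}\,O^\fe_{\delta_0}(e_I\varphi)\prod_{x\ne v}O^\fe_{\delta_0}(f_x)=m_{a_0}\,SO_{\delta_0}(e_I\varphi^H)\prod_{x\ne v}SO_{\delta_0}(f^H_x),$$
where the components outside $S$ are the units. The two products are equal and nonzero, and we cancel them. \qed

\section{Applications to endoscopy}

\subsection{Reduction to regular support}
We now prove statement (A).

\begin{lem}\label{approx}
If $f=e_If$, there is $\varphi\in C_c^\infty(G_\sr(F))$ such that $f$ and $e_I\varphi$ have the same orbital integrals.
\end{lem}

\begin{proof}
By Proposition \ref{finite}, $e_I$ selects finitely many Bernstein components. Their rational Grothendieck group is spanned by finitely many families $\Ind_{M_j}^G(\pi_j\otimes\psi)$, where $\pi_j$ is irreducible and $\psi$ runs over the unramified characters of the Levi subgroup $M_j(F)$ \cite[\S3]{BDK}, \cite{HL}.

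Let $\omega$ be the support of $f$. For $\phi\in C_c^\infty(\omega)$, the trace of $\phi$ on the $j$th family is $\tr(\pi_j\otimes\psi)(\phi_{M_j})$. This is a Laurent polynomial in $\psi$, whose exponents lie in a finite set depending only on $\omega$. So these traces define a linear map from $C_c^\infty(\omega)$ to a finite-dimensional space $E$. Let $E_0\subset E$ be the image of $C_c^\infty(\omega\cap G_\sr(F))$.

Exhaust $\omega\cap G_\sr(F)$ by compact open sets $\omega_n$. The complement of $G_\sr(F)$ has measure zero. By Proposition \ref{integrable}, the trace of $f\mathbf 1_{\omega_n}$ therefore tends to that of $f$ on every representation of finite length. Thus the image of $f$ lies in the closure of $E_0$, which is $E_0$.

Choose $\varphi\in C_c^\infty(\omega\cap G_\sr(F))$ with the same image as $f$. Then $f-e_I\varphi$ has trace zero on every irreducible representation. By Kazhdan's spectral density theorem, which holds in every characteristic \cite{HL}, it is a sum of commutators.
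\end{proof}

\subsection{Proof of Theorem \ref{main}}
By (T2) we may assume that $\fe$ is elliptic. Let $f$ be $L$-bi-invariant. We can choose $I$, depending only on $L$, with $e_If=f$. Take $\varphi$ as in Lemma \ref{approx}, and let $\varphi^H$ match $\varphi$ as in Lemma \ref{regular}. By Proposition \ref{commute},
$$SO_\delta(e_I\varphi^H)=O^\fe_\delta(e_I\varphi)=O^\fe_\delta(f)$$
for every strongly $G$-regular $\delta$. This proves (1).

If $\xi_*\cL$ is trivial on $I$, then $\cL$ is trivial on a fixed open subgroup of $I$. By Proposition \ref{finite} for $H_1$, the idempotent $e_I$ therefore selects finitely many Bernstein components of $H_1(F)$. Choose $L_H$ such that the representations in these components are generated by their $L_H$-fixed vectors. Then $e_I\varphi^H$ is a finite sum $\sum_i\alpha_i*e_{L_H}*\beta_i$. It has the same orbital integrals as $\sum_ie_{L_H}*\beta_i*\alpha_i*e_{L_H}$. This proves (2).

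The function $\varphi$ does not depend on $\fe$, and its support meets finitely many conjugacy classes of maximal tori. If none of these tori comes from $H$, we may take $\varphi^H=0$, and so $O^\fe(f)=0$. A given torus $T$ comes from only finitely many classes of elliptic data. Indeed, there are finitely many choices for the roots of $\wh H$ in $\wh T$. These roots and the Galois action on $\wh T$ determine $H$, and $Z(\wh H)^{\Gamma_F}/Z(\wh G)^{\Gamma_F}$ is finite. This proves (3). \qed

\subsection{Adelic transfer}
\begin{cor}\label{adelic}
Let $G$ be a connected reductive group over a global function field $K$. Fix an endoscopic datum and a $z$-pair for which there is a related pair of rational elements, and let $\Delta_\A$ be the adelic transfer factor of \cite[\S5.1]{Dil25}. For every $f\in C_c^\infty(G(\A))$ there is $f^H\in C_c^\infty(H_1(\A),\lambda_1^{-1})$ such that
$$SO_\delta(f^H)=\sum_\gamma\Delta_\A(\delta,\gamma)\,O_\gamma(f)$$
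for all $\delta\in H_{1,G\text{-}\sr}(\A)$. The sum is over the $G(\A)$-conjugacy classes related to $\delta$ at every place.
\end{cor}

\begin{proof}
We may assume that $f$ is factorizable. Write $\Delta_\A=\prod_x\Delta_x$ as in (T3). At almost all places $f_x$ is the unit of the spherical Hecke algebra, and by (T4) it is matched by the unit. Apply Theorem \ref{main} at the remaining places.
\end{proof}

\appendix
\section{Characters in positive characteristic}
This appendix proves the result on characters used above. Local integrability is due to Harish-Chandra in characteristic zero. For earlier work in characteristic $p$, see \cite{Lem,CGH,Tsa,AAGKS}. We use the approach to character values of Meyer and Solleveld \cite{MS10,MS12}, together with a quantitative form of Harish-Chandra's submersion principle \cite{HC81}. Related effective estimates appear in \cite{AGKS}.

\begin{prop}\label{integrable}
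The character of an irreducible representation $(\pi,V)$ of $G(F)$ is given by a locally integrable function $\Theta_\pi$. If $G$ is semisimple and simply connected and $\gamma\in G_\sr(F)$ is elliptic, then $\Theta_\pi(\gamma)=\sum_{\tau\subset X^\gamma}(-1)^{\dim\tau}\tr(\gamma\mid V_\tau)$.
\end{prop}

The last formula goes back to \cite{SS}.

\subsection{Elements which fix a point}
Suppose that $g_0$ fixes a point $x_0\in X$. Let $Q$ be the stabilizer of $x_0$, let $Q^1$ be its maximal compact subgroup, and put $\omega=g_0Q^1$. We prove integrability on $\omega$. The letter $c$ denotes various constants depending only on $\omega$ and $\pi$. We write $U_\tau=U^{(e)}_\tau$, and $D$ denotes the Weyl discriminant.

Fix a special vertex $o$, and put $L_n=U_o^{(n)}$. For an integer $R$, take the union over the apartments through $o$ of the polytopes $|\alpha(y-o)|\le R$. Here $\alpha$ runs over the reduced root system which defines the walls. This subcomplex is convex, being a ball for a Weyl-invariant norm. Intersecting over the finite orbit $Qo$, we get increasing finite convex $Q$-stable subcomplexes $\Sigma_R$. For large $R$, the complex $\Sigma_R$ lies between the balls of radii $R/c$ and $cR$ about $x_0$.

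For $g\in\omega$, put $\Theta_R(g)=\tr(g\mid V(\Sigma_R))$. These functions converge to the character as distributions on $\omega$. The resolution of $V(\Sigma_R)$ gives
\begin{equation}\label{lefschetz}
\Theta_R(g)=\sum_{\tau\subset\Sigma_R,\ g\tau=\tau}\pm\tr(g\mid V_\tau),\qquad|\Theta_R(g)|\le c\,\#\{\tau\subset\Sigma_R:g\tau=\tau\}.
\end{equation}

Fix an apartment through $x_0$. For each of the finitely many minimal parabolic subgroups $P$ attached to it, put $P_1=P(F)\cap U_{x_0}$. Every facet can be moved into this apartment by $Q^1$. The description of $U_\tau$ by root subgroups then shows:
\begin{equation}\label{contains}
\text{every $U_\tau$ contains a $Q^1$-conjugate of one of the groups $P_1$.}
\end{equation}

\emph{Step 1: $V^{L_n}\subset V(\Sigma_{cn})$ for large $n$.} Let $y$ be a vertex, and choose a Weyl chamber based at $o$ which contains it. Define $y'$ in this chamber by $\alpha(y'-o)=\min(\alpha(y-o),n+1)$ for the simple relative roots $\alpha$. For every positive root $\beta$ we have $\beta(y'-o)\le\beta(y-o)$, with equality unless $\beta(y'-o)\ge n+1$. The product decomposition into root subgroups gives $U_{y'}=(U_{y'}\cap L_n)(U_{y'}\cap U_y)$. Hence $e_{L_n}V_y\subset e_{L_n}V_{y'}\subset V(\Sigma_{cn})$. The $V_y$ span $V$, so the claim follows.

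\emph{Step 2: if $g\in\omega$ and $|D(g)|\ge q^{-n}$ with $n\geq 1$, then $\Theta_R(g)$ is independent of $R\ge cn$.} Put $T_g=\int_{Q^1}\pi(kgk^{-1})\,dk$, so that $\Theta_R(g)=\tr(T_g\mid V(\Sigma_R))$. By Step 1 it suffices to prove that $T_gV\subset V^{L_{cn}}$. Since $T_g$ commutes with $Q^1$, \eqref{contains} reduces us to vectors fixed by some $P_1$. So it suffices to show that the image of Haar measure under
$$\Psi\colon Q^1\times P_1\to G(F),\qquad(k,y)\mapsto kgk^{-1}y,$$
is left invariant under $L_{cn}$.

With $g'=kgk^{-1}$, the differential of $\Psi$ is the map $\fg\oplus\mathfrak p\to\fg$ given by $(Y_1,Y_2)\mapsto(\Ad(g')^{-1}-1)Y_1+Y_2$. It is surjective, even over $\overline F$, whenever $D(g')\ne0$. Indeed, a linear form annihilating its image is fixed by a maximal torus, and so has a closed orbit. The form also vanishes on $\mathfrak p$, so a cocharacter contracts it to zero.

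By the Nullstellensatz, a power of $D$ lies in the ideal generated by the maximal minors of this map. So the differential has a right inverse of norm at most $q^m$, with $m=cn$. Work in a fixed finite set of analytic charts. On a ball of radius $q^{-m-c}$, the map $\Psi$ is the composite of an isometry of the ball and the affine approximation of $\Psi$. To see this, apply the right inverse to the terms of degree at least two. The image of Haar measure therefore has a density which is constant on balls of radius $q^{-2m-c}$. This gives the required invariance.

\emph{Step 3: there is $\epsilon>0$ such that $\vol\{y\in P_1:|D(gy)|\le t\}\le ct^\epsilon$ for all $g\in\omega$ and $t>0$.} Let $B\subset P$ be a Borel subgroup over $\overline F$. The $B$-conjugates of $gB$ fill a Bruhat cell, whose closure contains $B$. So $D$ is not identically zero on $gP$, and hence not on any nonempty open subset of $gP(F)$. Apply the Weierstrass preparation theorem near a point of $\omega\times P_1$. It writes $D(gy)$ as a unit times a monic polynomial in one suitably chosen coordinate of $y$. A monic polynomial of degree $d\geq 1$ has absolute value at most $t$ on a set of measure at most $dt^{1/d}$. The claim follows by compactness.

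\emph{Conclusion.} By \eqref{contains}, the set $\{g\in\omega:g\tau=\tau\}$ is right invariant under a $Q^1$-conjugate of some $P_1$. It is either empty or a coset of the stabilizer $Q^1_\tau$. Steps 2 and 3 and \eqref{lefschetz} give
$$\|\Theta_{R+1}-\Theta_R\|_{L^1(\omega)}\le c\,q^{-\epsilon R/c}\sum_{\tau\subset\Sigma_{R+1}}\vol(Q^1_\tau).$$
The sum is $\vol(Q^1)$ times the number of $Q^1$-orbits of facets in $\Sigma_{R+1}$. Each orbit meets the fixed apartment, so this number is $O(R^{\dim X})$. Hence $\Theta_R$ converges in $L^1(\omega)$, and the character is integrable on $\omega$.

For elliptic regular $\gamma$ the set $X^\gamma$ is bounded, so \eqref{lefschetz} also gives the last assertion of Proposition \ref{integrable}.

\subsection{The remaining elements}
We use Casselman's theorem \cite{Cas} in the following form. Let $P=MN$ be a parabolic subgroup, with opposite $P^-=MN^-$, and let $\pi_N$ be the unnormalized Jacquet module.

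\begin{lem}\label{casselman}
Let $J=J_{N^-}J_MJ_N$ be a compact open subgroup with an Iwahori factorization. Let $m\in M(F)$ normalize $J_M$ and satisfy $mJ_Nm^{-1}\subset J_N$ and $m^{-1}J_{N^-}m\subset J_{N^-}$. Suppose that $m$ is compact modulo the center of $M$ and strictly contracts $N$. Then conjugation $J\times^{J_M}mJ_M\to JmJ$ is a bijection preserving the natural probability measures, and $\tr\pi(e_Jme_J)=\tr\pi_N(me_{J_M})$.
\end{lem}

\begin{proof}
For every $m'\in mJ_M$, the groups $P(F)$ and $P^-(F)$ consist of the elements whose forward, respectively backward, orbits under conjugation by $m'$ are bounded. So an element conjugating one such $m'$ to another lies in $M(F)$, and the map is injective. Its Jacobian has the constant absolute value $\delta_P(m)^{-1}=\vol(JmJ)/\vol(J)$. This gives the first assertion.

The map $V^J\to V_N^{J_M}$ is surjective, and it intertwines $e_Jme_J$ with $m$. The operator $e_Jme_J$ is nilpotent on its kernel, because $(e_Jme_J)^k=e_Jm^ke_J$. This gives the second assertion.
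\end{proof}

Let $g_0\in G(F)$ be arbitrary. Some power $g_0^{p^k}$ is semisimple, and so lies in an $F$-torus. Its valuation is a rational cocharacter defined over $F$ and centralized by $g_0$. This cocharacter defines $P=MN$ such that $g_0\in M(F)$ is compact modulo the center of $M$ and strictly contracts $N$.

Choose a point $y$ in the extended building of $M$ whose image in the reduced building is fixed by $g_0$. Lemma \ref{casselman} applies to $J=U_y^{(n)}$ for all $n$, and to all $m$ in a fixed neighborhood of $g_0$ in $M(F)$. The characteristic functions of the cosets $mJ_M$ span the test functions on this neighborhood. So near $g_0$, the pullback of the character of $\pi$ under the conjugation map of the lemma is given by the character of $\pi_N$. The latter is integrable near $g_0$ by \S A.1, applied to the constituents of $\pi_N$. This completes the proof of Proposition \ref{integrable}. \qed

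\end{document}
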